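# A Unique Single-Particle Mobility Edge in the Bichromatic Optical Lattice at Experimental Depths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cold atoms in two incommensurate optical lattices show coexisting localized and extended states, which has been interpreted as a single-particle mobility edge (SPME). We prove this interpretation for the continuum Hamiltonian, with no tight-binding approximation and no asymptotic limit. For primary depths between 4 and 8 recoil energies, and an explicit range of detuning depths and wavelength ratios, one critical energy divides the entire spectrum. The Lyapunov exponent is positive below it and zero above it. We locate this energy by an explicit formula with a rigorous error bound, and show that the lowest band has an intermediate phase at each of these depths.

**Introduction.—** Uncorrelated disorder localizes every state in one dimension [1]. A quasiperiodic potential allows a transition, which in the Aubry-André model occurs at the same coupling for all energies [2]. For two continuum lattices, numerics and approximate lattice models predict an energy-dependent transition instead [3–5]. Lüschen *et al.* observed the resulting intermediate phase [6]. They inferred the SPME from agreement with simulations, and could not access the critical energy. Later work extended the numerics to shallow lattices [7] and estimated mobility edges from commensurate approximants [8,9].

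The rigorous results known to us concern limits or other models. Two cosines localize the lowest energies at large amplitude [10], and high energies are extended [11]. Transitions occur when one frequency is asymptotically small [12]. Exact mobility edges have been proved for special tight-binding chains [13], using Avila's global theory [14]. None of these results determines the spectrum at the parameters of Ref. [6].

Here we treat those parameters directly. We combine Avila's theory with an expansion of Hill's determinant around a directed path in momentum space. All constants are evaluated by hand, and no simulation is used.

**Model.—** In recoil units, and after shifting $x$ and $\phi$, the Hamiltonian of Ref. [6] is

$$H=-\frac{d^2}{dx^2}-2a\cos 2x-2b\cos(2\beta x+\phi),\tag{1}$$

with $a=V_p/4$, $b=V_d/4$ and $\beta=\lambda_p/\lambda_d$. We assume

$$4\le V_p\le 8,\qquad 0<V_pV_d\le 2.4,\qquad 0.72\le\beta\le0.73 .\tag{2}$$

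Thus $1\le a\le2$ and $b\le0.15/a$. The experiment has $\beta\approx0.721$, and its intermediate-phase example $V_p=4$, $V_d=0.57$ satisfies (2). We write $s=a^2$ and $L=1+\beta$.

At $b=0$, let $[\epsilon_0,\epsilon_1]$ be the lowest band and $\epsilon_2$ the bottom of the next. The spectrum $\sigma(H)$ lies in the union of

$$I=[\epsilon_0-0.3/a,\ \epsilon_1+0.3/a]\quad\text{and}\quad[\epsilon_2-0.3/a,\infty).$$

We call $\sigma(H)\cap I$ the lowest band.

**Real vs. complex phase.—** Let $\gamma(E,y)$ be the Lyapunov exponent per primary period with $\phi$ replaced by $\phi-iy$, and let $\gamma(E)=\gamma(E,0)$. For irrational $\beta$ we use three known facts.

1. $\gamma(E,y)$ is even, convex and piecewise linear in $y$, with integer slopes [14].
2. If $E\in\sigma(H)$ and $\gamma(E)>0$, the slope at $y=0^+$ is nonzero [14,15].
3. $\gamma$ is jointly continuous in all parameters, including along rational approximants of $\beta$ [16].

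An energy is *subcritical* if $\gamma(E,y)=0$ for small $y$. Define

$$\ell(E)=\inf_y\,[\gamma(E,y)-y].$$

For $E\in\sigma(H)$, facts 1 and 2 have two consequences. If $\ell(E)<0$, the initial slope is zero, so $E$ is subcritical. If the slope equals one on some interval, then $\gamma(E)=\max\{0,\ell(E)\}$.

For $\beta=p/q$, the matrix $M$ of $H-E$ acts on momenta $\kappa\in k+(2/q)\mathbb Z$. Its diagonal is $\kappa^2-E$. After a diagonal similarity, its other entries are minus the following hop weights:

- *down*, $\kappa\to\kappa-2$, with weight $A$;
- *up*, $\kappa\to\kappa+2$, with weight $s/A$;
- *forward*, $\kappa\to\kappa+2\beta$, with weight $Be^{i\phi}$;
- *backward*, $\kappa\to\kappa-2\beta$, with weight $b^2e^{-i\phi}/B$.

Any $A,B>0$ with $y=\ln(B/b)+\beta\ln(A/a)$ may be used.

Hill's formula [17] expresses the discriminant $\Delta$ over the period $q\pi$ as
$$\Delta-2\cos q\pi k=(2-2\cos q\pi k)\det(\kappa^{-2}M).$$
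Averaging its logarithm over $k$ and $\phi$ gives

$$\gamma(E,y)=\frac1q\big\langle\ln|\det(\kappa^{-2}M)|\big\rangle .\tag{3}$$

Hadamard's inequality bounds the determinant by the product of its row norms. With $\rho^2=A^2+a^4/A^2+B^2+b^4/B^2$, this gives

$$\gamma(E,y)\le\frac14\int_{\mathbb R}\ln\frac{(\kappa^2-E)^2+\rho^2}{\kappa^4}\,d\kappa=\pi\,\mathrm{Re}\sqrt{-E+i\rho}.\tag{4}$$

By fact 3, the bound extends to irrational $\beta$. It holds at all lattice depths.

**Results.—** Define Mathieu's continued fraction and two derived functions:

$$D(\kappa)=\kappa^2-E-s\,g(\kappa+2),\qquad g=1/D,$$

$$\Theta(e)=\sum_{j\ge1}\prod_{i=1}^j s\,g(e+2i)\,g(e+2i+2\beta),$$

$$f(\xi)=\begin{cases}D(\xi)\,g(2L-\xi)\,[1+\Theta(2-\xi)],&1-\beta<\xi<L,\\ \Theta(-\xi),&|\xi|<1-\beta.\end{cases}$$

With $t(\xi)=1+f(\xi)+f(2\beta-\xi)$, put

$$\ell_0(E)=\ln(b\,a^\beta)+2L(1-\ln L)+\int_L^\infty\ln\frac{D(\kappa)}{\kappa^2}\,d\kappa+\int_\beta^L\ln t(\xi)\,d\xi .\tag{5}$$

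**Theorem.** *Assume (2), with $\beta$ irrational.*

*(a) There is an energy $E_c$ such that, throughout $\sigma(H)$, $\gamma(E)>0$ if and only if $E<E_c$. Every spectral energy above $E_c$ is subcritical.*

*(b) On the lowest band, $\gamma(E)=\max\{0,\ell(E)\}$. On all of $I$,*

$$\ell(E_2)-\ell(E_1)\le-0.04\,(E_2-E_1)\quad\text{for }E_1<E_2,\qquad|\ell-\ell_0|\le0.16 .$$

*(c) For every $V_p\in[4,8]$ there is an open interval of $V_d$, within (2), for which $E_c$ lies strictly between the bottom and the top of the lowest band.*

*Proof.* The Supplementary Material shows that slope one occurs for every $E\in I$ and proves the two inequalities. This gives (b).

For the higher bands, take $A=2\sqrt a$ and $B=2$ in (4). The band-edge equation $D(1)=-a$ gives $\epsilon_2\ge1+a-s/6$. Concavity or convexity in $a$ then yields

$$E\ge1.53+0.65(a-1),\quad y\ge3.089+0.44(a-1),\quad\rho^2\le8.26+5.75(a-1).$$

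The right side of (4) is smaller than $y$ when $\rho^2<c^2+2cE$, where $c=2y^2/\pi^2$. Here $c^2+2cE\ge9.6+6.3(a-1)$. Hence all higher bands are subcritical, and (a) follows from (b).

For (c), let $E_-<E_+$ be the ends of the lowest band. They differ because the spectrum has no isolated points, and they depend continuously on $b$. By (5), $\ell\to-\infty$ as $b\to0$.

Testing with the periodic ground state gives $E_-\le\epsilon_0$. At $b=0.15/a$ the Supplementary Material gives $\ell(\epsilon_0)>0$, so $\ell(E_-)>0$. At the largest $b$ with $\ell(E_-)=0$, part (b) gives $\ell(E_+)<0$. For slightly larger $b$ we therefore have $\ell(E_-)>0>\ell(E_+)$. ∎

**Corollary.** *Fix $V_p,V_d$ as in (2). For almost every $\beta\in[0.72,0.73]$ and almost every $\phi$, the spectrum below $E_c$ is pure point with exponentially decaying eigenfunctions. The spectrum above $E_c$ is purely absolutely continuous.*

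*Proof.* For analytic continuum potentials of this form, a positive Lyapunov exponent implies localization for almost every frequency and phase [18]. We apply this on countably many rectangles in $(\beta,E)$ on which $\gamma>0$.

Above $E_c$, take $\beta$ Diophantine. Subcritical cocycles can be conjugated arbitrarily close to constants [19]. They are then reducible to constant rotations whenever the rotation number is Diophantine with respect to $\beta$ [11,20].

The rotation number is an affine function of the integrated density of states, so this condition holds at almost every energy for the density of states. At those energies all solutions are bounded, and the spectral measure is absolutely continuous there [21]. The remaining energies carry no spectral weight for almost every $\phi$. ∎

Equation (5) determines the detuning depth at which $\ell(E)$ vanishes to within a factor $e^{\pm0.16}$. For orientation only, Simpson's rule at $V_p=4$, $\beta=0.72$ and $E=-0.3$ gives $\ell_0\approx\ln b+2.08$, or $V_d\approx0.50$. Reference [6] finds the extended phase at $V_d=0.4$ and the intermediate phase at $0.57$.

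Part (c) includes $V_p=8$, where Ref. [6] treats a single tube as having no SPME. The intermediate phase persists there, in agreement with the narrow window found numerically in Ref. [5].

**Summary and Outlook.—** At the experimental depths, the continuum bichromatic lattice has a single mobility edge, with localized states below it and extended states at all higher energies. The critical energy may lie in a gap, and we make no claim about states exactly at $E_c$. The proof does not cover $V_p<4$ or $V_pV_d>2.4$. It would be interesting to know for which other parameters $\ell$ remains monotone.

## Supplementary Material

Throughout, $E\in I$ and a prime denotes $\partial_E$. We work at $\beta=p/q$ and take the irrational limit at the end.

### Bounds on the continued fraction

The band edges $\epsilon_0,\epsilon_1,\epsilon_2$ solve $E=-2sg(2)$, $D(1)=a$ and $D(1)=-a$, respectively. Put
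$$N(\kappa)=-D'(\kappa)=1+sg(\kappa+2)^2N(\kappa+2).$$
Induction on the truncated fraction shows that $D$ increases and $N$ decreases with $\kappa\ge1-\beta$. With $u=D(1)$,

$$\kappa^2-1+u\le D(\kappa)\le\kappa^2-E\qquad(\kappa\ge1).$$

Since $N(1)\le1+0.016s$, we have $u\ge a-0.3/a-0.0048a$.

The function $-\epsilon_0$ is convex in $a$. Its equation bounds it by $0.46$ at $a=1$ and by $1.53$ at $a=2$. Hence $-E\le0.92a-0.16$. Using $u\le1-E-s/(9-E)$, we obtain

$$0.695\le u\le0.84+0.92a-0.093s\le2.31,\qquad s\le\min\{4,\,u^2+0.62\}.\tag{S1}$$

The numerical bounds below follow by inserting these inequalities and maximizing an elementary function of $u$. For example, $N\le1.02$ for $\kappa\ge L$.

For $0\le v\le\beta$, subtracting the recursions for $D$ gives

$$0\le D(1+v)-(u+2v+v^2)\le\sigma_+=\frac{s(6.1v+v^2)}{(u+8)(u+8+6v+v^2)}\le0.14,$$

$$0\le(u-2v+v^2)-D(1-v)\le\sigma_-=\frac{s(6.1v-v^2)}{(u+8)(u+4.15)}\le0.42v.\tag{S2}$$

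We choose $A=u+1.95\le D(L)$. All hop weights are held fixed when we differentiate in $E$.

### Reduction to one amplitude per column

The sites form $q$ *columns* $\kappa+2\mathbb Z$, which forward hops permute cyclically. Call $|\kappa|<L$ the *window*, and the other sites *outer*.

Column $n$ has exactly one site $e_n\in(\beta-1,L)$. It is *double* if $e_n>1-\beta$, in which case $e_n-2$ also lies in the window. Otherwise it is *single*.

Let $-\bar e_n$ be the leftmost window site of the column. Thus $\bar e=2-e$ for a double column and $\bar e=-e$ for a single one, and $\bar e_{n-1}+e_n=2\beta$. After averaging over $k$, $e_n$ is uniformly distributed, and a fraction $\beta$ of columns is double. Single columns are at least three steps apart.

Eliminate the outer sites by a Schur complement. Let $K$ be the outer Green's function without forward or backward hops. Its entries are nonnegative and increase with $E$. Four kinds of moves remain:

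- $\mathcal F$, a direct forward hop from $-\bar e_{n-1}$ to $e_n$;
- $\mathcal B$, its reverse;
- $\mathcal R$, an excursion through $\kappa>L$ between sites $e$;
- $\mathcal L$, an excursion through $\kappa<-L$ between sites $-\bar e$.

Each excursion contains at least one forward or backward hop. Reflection combined with path reversal exchanges $\mathcal R$ and $\mathcal L$, so it suffices to estimate $\mathcal R$.

In a double column, the amplitudes $\psi^+$ at $e$ and $\psi^-$ at $-\bar e$ obey

$$D(e)\psi^+-\tfrac sA\psi^-=\mathcal F\psi^-+\mathcal R\psi^+,\qquad D(\bar e)\psi^--A\psi^+=\mathcal L\psi^-+\mathcal B\psi^+ .$$

Solving the second equation for $\psi^+$ leaves the $q\times q$ matrix

$$S=\delta-\mathcal F-\lambda\mathcal L-(\mathcal R+\lambda\mathcal B)(1-Z\mathcal B)^{-1}(\alpha+Z\mathcal L).\tag{S3}$$

The diagonal matrices in (S3) are:

| | $\alpha$ | $\lambda$ | $Z$ | $\delta$ |
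|---|---|---|---|---|
| double | $D(\bar e)/A$ | $D(e)/A$ | $-1/A$ | $[D(e)D(\bar e)-s]/A$ |
| single | $1$ | $1$ | $0$ | $e^2-E-sg(2+e)-sg(2-e)$ |

The matrix $Z\mathcal B$ is nilpotent, so this step contributes exactly one factor $A$ per double column to $|\det M|$.

The excursions from $e$ with one forward hop and no backward hop have total weight $B\omega(e)$. Here $\omega=Ag(e+2\beta)[1+\Theta(e)]$ for a double column and $\omega=\Theta(e)$ for a single one. The terms of (S3) with just one forward hop therefore sum to $-Bt_n$, where $t_n=t(e_n)$.

A further diagonal similarity lets $B$ vary between columns at fixed geometric mean. Choose $B_n=w/t_n$, and absorb the phase $e^{i\phi}$ in the cyclic shift $T$. Then

$$S=\delta-wT-Y=-wT(1-X),\qquad X=(wT)^{-1}(\delta-Y),$$

where $Y$ collects all other terms. Equation (3) becomes

$$\gamma(E,y)-y=\ell_0+\frac1q\Big\langle\ln|\det(1-K\mathcal W)|+\ln|\det(1-X)|\Big\rangle.\tag{S4}$$

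Here $\mathcal W$ contains the forward and backward hops between outer sites. The estimates below show that all the series involved converge for $1.5\le w\le2.5$.

Averaging over $\phi$ removes loops that wind around the ring of columns. The remaining loops do not depend on $w$, so the right side of (S4) does not depend on $y$.

### The diagonal term and the main hop

For a double column write $e=1\pm v$. Equation (S2) gives

$$-0.64-v^2(4-2u-v^2)-\sigma_-(u+2v+v^2)\le A\delta\le(u+v^2)^2-4v^2+0.14u-s .$$

For a single column, $s[g(2+e)+g(2-e)]\le2s/(u+3)+1.2e^2$. Hence

$$u-1.016+\frac s{u+8.41}-\frac{2s}{u+3}\le\delta\le0.08-E-\frac{2s}{4.08-E}.$$

By (S1), $|\delta|\le\bar\delta$, where $\bar\delta=0.80$ for $u\le1.1$ and $\bar\delta=0.62$ for $u\ge1.1$.

The derivatives satisfy

$$A|\delta'|\le N(1-\beta)(2u+2v^2+\sigma_+)+0.02\qquad\text{(double)},$$
$$0<-\delta'\le1+1.02s\,[g(L)^2+g(2)^2]\qquad\text{(single)}.$$

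The mean of $v^2$ is $\beta^2/3$. The resulting bounds appear in the final table.

Next put $r(\xi)=D(\xi)g(2L-\xi)$ for $\xi>1-\beta$. Then $-0.036\le r\le1$. Also $r\le0.44$ for $\xi\le3\beta-1$, and $r\ge0.2$ for $\xi\ge3\beta-1$. The latter case occurs exactly when the other column joined by the hop is single.

Summing the series for $\Theta$ gives $\Theta\le0.046$ and $\Theta'\le0.012$ in double columns. In single columns, $\Theta\le0.1$ and $\Theta'\le0.037$.

If $D(\xi)<0$, then $D(\xi)+D(2\beta-\xi)>0$, and the positive term has the larger coefficient in $t$. Therefore

$$1\le t\le2.15,\qquad t\ge0.962\,(1+r),\qquad t\ge1+r\ge1.2\ \text{ next to a single column}.\tag{S5}$$

Since $N$ decreases and $r\le1$, we have $r'\le0$. Only $\Theta'$ can make $t'$ positive. At most a fraction $0.56$ of hops touch a single column, so

$$\langle(t'/t)_+\rangle\le0.006+0.56\times0.037/1.2<0.024 .\tag{S6}$$

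### Bounding the excursions

Set $\Lambda(\kappa)=Ag(\kappa)\le1$ for $\kappa>L$, and $\Lambda=1$ in the window. The weight for returning from $\kappa$ to the window within one column is at most $\Lambda(\kappa)$.

Let $\kappa_1<\kappa_2<\dots$ be the outer sites to the right of the window in one column. Put $\varepsilon=sg(3+\beta)/A\le0.072$. For a nonincreasing $\mu\ge0$, the tridiagonal equation for $K$ shows that $\varrho_j=(K^{\mathsf T}\mu)(\kappa_j)/\Lambda(\kappa_j)$ satisfies

$$\varrho_j\le\frac{\mu(\kappa_j)}{A(1-\varepsilon)}+\Lambda(\kappa_{j-1})\,\varrho_{j-1},\qquad\varrho_0=0 .\tag{S7}$$

Write $\hat g=g/(1-\varepsilon)$. We have

| $\kappa$ | $L$ | $3-\beta$ | $1+3\beta$ | $3+\beta$ | $3+3\beta$ | $5+\beta$ |
|---|---|---|---|---|---|---|
| $\hat g\le$ | 0.39 | 0.214 | 0.107 | 0.0763 | 0.04 | 0.0322 |

Also $\Lambda(3-\beta)\hat g(3+\beta)\le0.0465$, $\Lambda(3+\beta)\le0.29$ and $1/[A(1-\varepsilon)]\le0.391$.

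Apply (S7) to $\mu=\Lambda(\cdot+2\beta)$, $\Lambda(\cdot-2\beta)$ and $\Lambda$. At $w=1$, each further event in an excursion costs at most:

- $0.079$ for a forward hop out of a double column, where $\kappa_1\ge3-\beta$;
- $0.147/t\le0.123$ for a forward hop out of a single column;
- $0.61\,b^2t\le0.03$ for a backward hop, since $b^2t\le0.049$;
- $0.47$ for an energy derivative, since $K'=K^2$.

Mark the net displacement in columns by powers of $\zeta$, and an energy derivative by $\tau$. The continuations from an outer site are then dominated, coefficient by coefficient, by $\Lambda\Phi$, where

$$\Phi=(1-0.123\zeta-0.03/\zeta-0.47\tau)^{-1}.$$

It remains to bound the first event of an excursion. Let $U_j=\prod_{i\le j}sg(e+2i)/A$ be the amplitude at $e+2j$. If the first event is a forward hop, its weight is at most $\omega^\sharp/t$, where

$$\omega^\sharp(e)=\sum_jU_j\,\Lambda(e+2j+2\beta).$$

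The sum starts at $j=0$ for double columns and at $j=1$ for single ones. For single columns, $\omega^\sharp\le0.105$. For double columns,

$$\omega^\sharp\le Ag(e+2\beta)(1+\theta),\qquad\theta=\frac{0.45s}{A(u+4.15)}\le0.08 .$$

Put $\Sigma(\xi)=D(\xi)+D(2L-\xi)$. By (S5), $g(2L-\xi)/t\le1/[0.962\,\Sigma(\xi)]$. By (S2),

$$\Sigma\ge2u+3.91,\qquad\Sigma(1+v)\Sigma(1-v)\ge0.997(2u+4.95)^2 .$$

These inequalities give

$$|\alpha|\le1.05,\qquad|\alpha'|\le0.4,\qquad\frac{|\alpha|\omega^\sharp}t\le0.54,\qquad\frac{|\alpha'|\omega^\sharp}t\le0.22,$$

$$\frac{|Z|\omega^\sharp}t\le0.205,\qquad\frac{|Z|\,\omega^\sharp(e_n)\,\omega^\sharp(\bar e_n)}{t_nt_{n+1}}\le0.078 .\tag{S8}$$

When $\alpha<0$, the constant $0.54$ improves to $0.039$.

A backward hop as first event has weight at most $b^2t\,s\hat g(L)/A\le0.0073$. A derivative as first event has weight $\sum_{j\ge1}U_j\Lambda(e+2j)\le sg(L)\hat g(L)\le0.3$, and must be followed by a hop. These two alternatives are dominated by

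$$\varpi=0.0073/\zeta+0.3\tau\,(0.123\zeta+0.03/\zeta).$$

### Corrections without backward hops

A term of $Y$ with $j+1$ forward hops skips $j$ columns. It belongs to $\mathcal R\alpha$, $\lambda\mathcal L$ or $\mathcal RZ\mathcal L$. The last kind is negative. The first two are positive unless $\alpha$ or $\lambda$ is negative. It therefore suffices to take the larger of the positive and negative totals.

Let $q_j$ and $\dot q_j$ bound these entries of $Y$ and $Y'$ at $w=1$.

For one skipped double column, the totals are at most
$$2(0.54)(0.079)\quad\text{and}\quad0.078+2(0.039)(0.079).$$
For one skipped single column the entry is positive. If $r_1,r_2\in[0,1]$ belong to its two neighbors, the entry is at most

$$\frac{1.08\times0.147\,(r_1+r_2)}{(1+r_1)(1+r_2)}\le0.0794 .$$

Thus $q_1=0.0854$.

For the derivative, the logarithmic derivative of $\omega(e)\omega(\bar e)$ in a double column is at most $1.02[g(L)+g(1+2\beta)]+0.024\le0.591$. The negative and positive totals are at most

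$$0.078(0.591)+2(0.079)(0.22)+0.007,\qquad2(0.079)\,[0.54(0.94)+1.05(0.3)(0.123)].$$

The term $0.007$ accounts for negative $\alpha$ or $\lambda$. In a single column the corresponding totals are at most $0.055$ and $0.082$. Thus $\dot q_1=0.09$.

For $j\ge2$, put $P_j=0.079\times0.123^{j-2}$. Because single columns are at least three steps apart, the terms containing $Z$ total at most $0.078jP_j$. The other terms total at most $0.133P_j$, of which at most $0.01P_j$ is negative.

Differentiation multiplies the terms containing $Z$ by at most $0.47(j+1)+0.13$. Differentiating $\alpha$ and $\lambda$ adds at most $0.055P_j$. We may therefore take

$$q_j=0.085jP_j,\qquad\dot q_j=(1+j/2)\,q_j\qquad(j\ge2).\tag{S9}$$

### Corrections with backward hops

By (S3) and (S8), the terms of $S$ other than $\delta$ and $\mathcal F$ are dominated, to first order in $\tau$, by

$$\begin{aligned}&2\big[(0.54+0.22\tau)\zeta+(1.05+0.4\tau)\varpi\big]\Phi+\big(0.078\zeta^2+0.41\zeta\varpi+0.38\varpi^2\big)\Phi^2\\&\qquad+\big[1.05+0.4\tau+(0.205\zeta+0.38\varpi)\Phi\big]^2\,\frac{0.049}{\zeta-0.019}.\end{aligned}$$

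The three summands bound $\mathcal R\alpha+\lambda\mathcal L$, $\mathcal RZ\mathcal L$, and the terms containing $\mathcal B$.

Keep only monomials containing a backward weight ($0.03$, $0.0073$ or $0.049$), and divide by $\zeta$ to account for $T^{-1}$. Expanding $\Phi$ gives the following approximate coefficients.

| power of $\zeta$ | $-2$ | $-1$ | $0$ | $1$ | $2$ |
|---|---|---|---|---|---|
| $\tau^0$ | 0.0718 | 0.0595 | 0.0186 | 0.0043 | 0.0009 |
| $\tau^1$ | 0.078 | 0.079 | 0.032 | 0.009 | 0.002 |

The tails decay geometrically, with limiting ratios below $0.124$ and $0.031$. The two series are dominated by

$$\frac{0.075}{\zeta(\zeta-0.04)}+\frac{0.062}\zeta+0.02+0.0045\zeta+\frac{0.001\zeta^2}{1-0.18\zeta},$$

$$\frac{0.085}{\zeta(\zeta-0.06)}+\frac{0.085}\zeta+0.034+\frac{0.01\zeta}{1-0.26\zeta}.\tag{S10}$$

### Summing the loops

Combining the preceding bounds, the entries of $X$ with displacement $j$ are at most $x_jw^j$, where

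$$x(\zeta)=\sum_jx_j\zeta^j=\frac{0.075}{\zeta(\zeta-0.04)}+\frac{\bar\delta+0.062}\zeta+0.02+\frac{0.09\zeta}{1-0.18\zeta}.$$

Since $x<1$ on $[1.5,2.5]$, the expansion of $\ln\det(1-X)$ converges there.

Let $G_j$ be the constant term of $\zeta^j/(1-x)$ on $|\zeta|=2$. The equation $x=1$ has exactly one root $\zeta_+$ outside that circle, and $1-x(\infty)=1.48$. Taking the residue gives

$$G_{-j}=\frac{\zeta_+^{-j-1}}{(dx/d\zeta)(\zeta_+)}\quad(j\ge1),\qquad G_0=\zeta_+G_{-1}+\frac1{1.48}.$$

If $x(\zeta_0)\le1$, the numbers $x_j\zeta_0^j$ define a substochastic random walk. Its Green's function is largest at the starting point, so $G_j\le G_0\zeta_0^j$ for $j\ge0$.

We now differentiate (S4). The outer determinant contributes at most

$$-\int_L^\infty gN\,d\kappa\le-\int_L^\infty\frac{d\kappa}{\kappa^2-E}.\tag{S11}$$

Its loops only lower this value, since they are positive, increase with $E$, and enter $\ln\det(1-K\mathcal W)$ with a minus sign.

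The remaining contribution is the average of $q^{-1}\mathrm{Re}\,\mathrm{Tr}\,S^{-1}S'$. It has three parts.

1. **The $t'$ term.** Each $t_n'/t_n$ multiplies a diagonal entry of $(1-X)^{-1}$, whose real part lies in $[2-G_0,G_0]$. This interval is positive. By (S6), the contribution is at most $0.024\,G_0$.
2. **The $\delta'$ term.** A double column contributes at most $|\delta'|G_{-1}$. In a single column, $\delta'<0$ and the first-order term without backward hops is positive. That term can be dropped, leaving $|\delta'|(G_{-1}-0.085)$.
3. **The $Y'$ term.** This is at most $\sum_j\dot x_jG_j$. Here $\dot x_j$ is the coefficient in the second series of (S10), plus $\dot q_j$ when $j\ge1$.

For $u\le1.1$ we have $-E=u-1+sg(3)\le0.302$. In general $-E\le1.68$. The resulting values are:

| | $u\le1.1$ | $u\ge1.1$ |
|---|---|---|
| mean of $\lvert\delta'\rvert$, double columns | 0.93 | 1.34 |
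| $\lvert\delta'\rvert$, single columns | 1.32 | 1.46 |
| $\zeta_+$ | 3.256 | 3.370 |
| $\zeta_0$ | 1.09 | 0.88 |
| $G_{-1}$ | 0.215 | 0.171 |
| $G_0$ | 1.375 | 1.25 |
| $t'$ term | 0.033 | 0.030 |
| $\delta'$ term | 0.193 | 0.202 |
| $Y'$ term, $j<0$ | 0.024 | 0.019 |
| $Y'$ term, $j\ge0$ | 0.261 | 0.189 |
| **Sum of the four terms** | **0.511** | **0.440** |
| **Lower bound on the last integral in (S11)** | **0.559** | **0.496** |

The derivative of (S4) is therefore below $-0.04$ throughout $I$.

The last term of (S4) is bounded in modulus by the constant term of $-\ln(1-x)$. By Jensen's formula this equals $-\ln(1.48\times0.18\,\zeta_+)$, which is at most $0.143$ and $0.108$ in the two cases.

For the outer loops, use the symmetric gauge $A=a$. The trace of $K$ on one half-column is $\sum_jg(\kappa_j)N(\kappa_j)\le0.58$, which also bounds $\|K\|$. Its mean trace per column is at most $0.62$. The outer loops thus total at most

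$$0.62\sum_{j\ge1}\frac1{2j}\binom{2j}j\,b^{2j}\,0.58^{2j-1}<0.01 .$$

So (S4) differs from $\ell_0$ by at most $0.153$, and by at most $0.118$ when $u\ge1.1$.

### The irrational limit

As $q\to\infty$, the Riemann sums $q^{-1}\sum_n\ln t_n$ converge uniformly in $k$. For large $q$ there is therefore an interval of $y$, of fixed length and in a bounded set, on which $w\in[1.5,2.5]$ for every $k$.

On that interval $\gamma(E,y)-y$ is constant. By convexity, the constant is its minimum $\ell(E)$.

By fact 3, the affine piece, the monotonicity estimate and the error bound all pass to irrational $\beta$. The same argument shows that $\ell$ is continuous in $(E,b)$. This proves the statements used for part (b).

### Positivity at the bottom of the band

Take $E=\epsilon_0=-m$ and $b=0.15/a$. The band-edge equation gives $\sqrt{4+2s}-2\le m\le1.53$. Hence $u\ge1.3$, and $f\ge0$ everywhere.

For $\kappa\ge L$ we have $D(\kappa)\ge\kappa^2+\mu$, with $\mu=0.378+0.6(a-1)$. The first integral in (5) is thus at least

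$$\frac\mu L-\frac{\mu^2}{6L^3}\ge0.213+0.28(a-1).$$

For $\xi\ge\beta$ we have $D(\xi)\ge\xi^2+0.67m$, and therefore $r(\xi)\ge0.88\,\xi^2/(2L-\xi)^2$. The function $\ln[1+0.88\,\xi^2/(2L-\xi)^2]$ is convex on $[\beta,L]$. The two-point midpoint rule then bounds the second integral in (5) below by $0.263$.

Finally, $\ln(ba^\beta)\ge-1.898-0.28(a-1)$ and $2L(1-\ln L)\ge1.563$. Adding these bounds gives

$$\ell(\epsilon_0)\ge-1.898+1.563+0.213+0.263-0.118>0,$$

as required for part (c).
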